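\documentclass[12pt,reqno]{amsart}

\usepackage[a4paper,margin=2.85cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\allowdisplaybreaks[3]
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Sph}{\mathbb S}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sA}{\mathscr A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\M}{\mathsf M}
\newcommand{\Hopf}{\mathsf H}
\newcommand{\lk}{\operatorname{lk}}
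\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\inner}[2]{\langle #1,#2\rangle}

\title[An explicit gap for the M\"obius cross energy]
{An Explicit Gap Theorem for the M\"obius Cross Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53A31, 58E05; Secondary 57K10, 49Q10}
\keywords{M\"obius cross energy, Hopf link, critical-value gap, light cone}

\begin{document}

\begin{abstract}
We prove that, up to M\"obius transformations and reparametrizations, the Hopf
link is the only critical pair of the M\"obius cross energy with energy at most
$\frac{10}{3}\pi^2$. The result holds in $\Sph^n$ for every $n\ge3$ and needs
no topological hypothesis. The constant cannot be replaced by $4\pi^2$, and
below $4\pi^2$ both components of a critical pair are embedded. We also obtain
a proof of the Agol--Marques--Neves inequality for linked curves without
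min-max theory, and a new lower bound for linking number two.
\end{abstract}

\maketitle

\section{Introduction and main theorem}\label{sec:intro}

Let $n\ge3$, and let $g_0$ be the round metric of the unit sphere
$\Sph^n\subset\R^{n+1}$. Two disjoint rectifiable closed curves
$\Gamma=(\gamma_1,\gamma_2)$ in $\Sph^n$ have \emph{M\"obius cross energy}
\[
 E(\Gamma)=\int_{\gamma_1}\int_{\gamma_2}
 \frac{\dd\ell_1\dd\ell_2}{|\gamma_1-\gamma_2|^2},
\]
where distances are chordal and length is counted with multiplicity. This
M\"obius invariant analogue of O'Hara's knot energy \cite{Ohara} goes back to
Freedman, He, and Wang \cite{FHW}; see \cite{KK} for higher dimensions. The
basic example is the Hopf link
\[
 \Hopf=\bigl((\cos s,\sin s,0,0),\ (0,0,\cos t,\sin t)\bigr)
 \subset\Sph^3\subset\Sph^n,\qquad E(\Hopf)=2\pi^2 .
\]

In $\Sph^3$, the Gauss integral gives $E\ge4\pi|\lk|$, where $\lk$ is the
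linking number. It was conjectured in \cite{FHW} that $\Hopf$ has the least
energy among non-split links, that is, links whose components are not separated
by an embedded two-sphere. He \cite{He} showed that the least energy is attained
by a link isotopic to $\Hopf$. Agol, Marques, and Neves \cite{AMN} then proved
the conjecture by the min-max theory of minimal surfaces. To discuss critical
points other than minimizers, we use the setting of Li and Li \cite{LL}.

\begin{definition}
Let $\Sph^1=\R/2\pi\Z$.
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\item $\sA_n$ is the set of pairs of curves in $H^2(\Sph^1,\Sph^n)$ with nowhere
vanishing velocities and disjoint images. A component may intersect itself.
\item A pair in $\sA_n$ is \emph{weakly critical} if the first variation of $E$
vanishes along all $H^2$ fields tangent to $\Sph^n$.
\item ${\rm G}\cdot\Hopf$ consists of the M\"obius images of $\Hopf$, with each
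component reparametrized by an arbitrary $H^2$ diffeomorphism of $\Sph^1$.
\end{enumerate}
\end{definition}

A reflection maps $\Hopf$ to a reparametrization of itself, so it does not
matter whether the M\"obius transformations are required to preserve
orientation. In analogy with the gap theorem of Mondino and Nguyen \cite{MN} for
Willmore tori, Li and Li proved the following.

\begin{theorem}[Li--Li \cite{LL}]\label{thm:LL}
For some $\eps_0>0$, all non-split weakly critical pairs in $\sA_3$ of energy at
most $2\pi^2+\eps_0$ lie in ${\rm G}\cdot\Hopf$.
\end{theorem}

Their proof uses compactness and the equality case of \cite{AMN}, and it gives
no value for $\eps_0$. Our main theorem shows that one can take
$\eps_0=\frac43\pi^2$, drop non-splitness, and work in any dimension.

\begin{theorem}\label{thm:main}
Let $n\ge3$, and let $\Gamma\in\sA_n$ be weakly critical with
\[
 E(\Gamma)\le\frac{10}{3}\,\pi^2 .
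\]
Then $\Gamma\in{\rm G}\cdot\Hopf$.
\end{theorem}

In particular there is no critical value below $2\pi^2$. This does not follow
from \cite{AMN}: split pairs can have arbitrarily small energy, and for $n\ge4$
any two curves can be pulled apart.

\begin{remark}\label{rem:optimal}
Let $\Hopf_{k,l}$ be the Hopf link with its components traversed $k$ and $l$
times. It is weakly critical and has energy $2\pi^2kl$. The pair $\Hopf_{2,1}$
shows that Theorem~\ref{thm:LL} fails for $\eps_0=2\pi^2$. We expect that
Theorem~\ref{thm:main} holds whenever $E(\Gamma)<4\pi^2$. We do not prove this,
and the range $\frac{10}3\pi^2<E<4\pi^2$ remains open.
\end{remark}

In that range we have the following analogue of the Li--Yau inequality
\cite{LY}. It is sharp for every $k$, as $\Hopf_{k,1}$ shows.

\begin{theorem}\label{thm:mult}
If a component of a weakly critical pair $\Gamma\in\sA_n$ passes $k$ times
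through some point, then $E(\Gamma)\ge2\pi^2k$. In particular, both components
are embedded if $E(\Gamma)<4\pi^2$.
\end{theorem}

Applying Theorem~\ref{thm:main} to minimizers gives bounds for arbitrary links.

\begin{corollary}\label{cor:lk}
Let $\Gamma$ be a pair of disjoint rectifiable closed curves in $\Sph^3$.
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\item If $|\lk(\Gamma)|=1$, then $E(\Gamma)\ge2\pi^2$. Equality holds only if
$\Gamma$, parametrized with constant speed, lies in ${\rm G}\cdot\Hopf$.
\item If $|\lk(\Gamma)|\ge2$, then $E(\Gamma)>\frac{10}3\pi^2$.
\end{enumerate}
\end{corollary}

Part (i) is the theorem of \cite{AMN}, to which He's result reduces the
non-split case; only its proof is new. For linking number two, part (ii) raises
the Gauss bound $8\pi\approx25.1$ to $\frac{10}3\pi^2\approx32.9$.

The proof of Theorem~\ref{thm:main} is a dimension count. We lift a critical
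pair to the light cone, a model used for knot energies by Langevin and O'Hara
\cite{LO}. The coordinates of the lift solve a self-adjoint linear system and
span at least five dimensions of its kernel. Unless the pair is some
$\Hopf_{k,l}$, the system also has two negative directions. This step adapts the
theorem of Harrell and Loss \cite{HL} on the operator $-\partial_s^2-\kappa^2$,
by a balancing argument in the spirit of Hersch \cite{Hersch} and Li and Yau
\cite{LY}. On the other hand, if $E\le\frac{10}3\pi^2$, the system is positive
on a subspace of codimension six.

\medskip
\paragraph{\bf Outline of the paper.}
Section~\ref{sec:first} derives the Euler--Lagrange equation in the light cone
and computes its coefficients. Section~\ref{sec:index} proves
Theorem~\ref{thm:mult} and produces the seven nonpositive directions.
Section~\ref{sec:curves} proves an inequality for closed curves in Euclidean
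space, from which Section~\ref{sec:coercive} deduces positivity in codimension
six. Theorem~\ref{thm:main} and Corollary~\ref{cor:lk} are proved in
Section~\ref{sec:gap}.

\section{The Euler--Lagrange equation in the light cone}\label{sec:first}

In this section, we choose a M\"obius invariant lift of a critical pair and
express its equation through the moments of a family of Euclidean curves. Here
and in Sections~\ref{sec:index} and~\ref{sec:coercive}, $\Gamma\in\sA_n$ is
weakly critical.

Put $\rho_j(z)=\int_{\gamma_j}|z-\gamma_j|^{-2}\dd\ell_j$. As observed in
\cite{FHW,He}, $E(\Gamma)$ is the length of $\gamma_1$ in the smooth metric
$\rho_2^2g_0$ on the complement of $\gamma_2$, and vice versa. So each component
is a closed geodesic of a smooth metric, and it becomes smooth after an $H^2$
change of parameter (see also \cite[Sections 2 and 3]{LL}). We use the
parameters
\[
 \dd s=\frac{\rho_2}{\pi}\dd\ell_1,\qquad \dd t=\frac{\rho_1}{\pi}\dd\ell_2,
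 \qquad s,t\in\R/L\Z,\qquad L=\frac{E(\Gamma)}{\pi}.
\]
Integrals in $s$ or $t$ are over $\R/L\Z$ unless limits are shown. We write
$(\cdot,\cdot)$ and $\|\cdot\|$ for the product and norm of $L^2(\R/L\Z)$.

Let $\inner{\cdot}{\cdot}$ be the Lorentz product on $\R\times\R^{n+1}$, negative
on the first factor. Points of $\Sph^n$ are future null rays, and Lorentz maps
preserving the time orientation induce the M\"obius transformations. Define
\[
 x(s)=\frac{\rho_2(\gamma_1)}{\pi}(1,\gamma_1),\qquad
 y(t)=\frac{\rho_1(\gamma_2)}{\pi}(1,\gamma_2),\qquad
 w(s,t)=-\frac1{\inner{x(s)}{y(t)}}>0 .
\]
Since $-\inner{(1,z)}{(1,z')}=\frac12|z-z'|^2$ for $z,z'\in\Sph^n$, we have
\begin{equation}\label{eq:normal}
 \inner{x'}{x'}=\inner{y'}{y'}=1,\qquad
 \int w\dd t=2\pi,\qquad\int w\dd s=2\pi .
\end{equation}
For fixed $s$, the relation $\dd\phi=w\dd t$ therefore defines a parameter
$\phi\in\R/2\pi\Z$ on the second component. We denote the mean and the
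derivative in $\phi$ by
\[
 \M[h]=\frac1{2\pi}\int h\,w\dd t,\qquad \dot h=w^{-1}\partial_th,
\]
and we put $m(s)=\M[wy]$. Objects obtained by exchanging the two components
carry a tilde.

\begin{lemma}\label{lem:EL}
There is a function $\lambda(s)$ such that $x''=\lambda x+m$.
\end{lemma}

\begin{proof}
The formula $E=\frac12\iint|x'||y'|\,w\dd s\dd t$ holds for arbitrary lifts to
the future light cone and arbitrary parameters. Varying $x$ in the cone with
velocity $\zeta\perp x$ and using \eqref{eq:normal}, we get
\[
 0=\frac12\iint\bigl(w\inner{x'}{\zeta'}+w^2\inner{y}{\zeta}\bigr)\dd s\dd t
  =\pi\int\inner{m-x''}{\zeta}\dd s .
\]
Hence $m-x''\in(x^\perp)^\perp=\R x$.
\end{proof}

Since $\inner{x}{x}=0$ and $\inner{x}{m}=-1$, the space $\{x(s),m(s)\}^\perp$ is
Euclidean. Let $Y(s,t)$ be the orthogonal projection of $wy$ to this space, and
set
\[
 p=\inner{wy}{x'},\qquad a=\M[|Y|^2],\qquad b=\M[p^2],\qquad
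 \Xi=6(p^2-b)-(|Y|^2-a).
\]
Thus $a$ and $b$ are functions of $s$, and $\M[\Xi]=0$. Geometrically,
$Y(s,\cdot)$ is the image of $\gamma_2$ under an inversion that sends
$\gamma_1(s)$ to infinity.

\begin{proposition}\label{prop:moments}
For each $s$, the following hold.
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\item $|\dot Y|=1$, $\M[Y]=0$, and $0<a\le1$.
\item $x'$ is a unit vector in $\{x,m\}^\perp$, $p=\inner{Y}{x'}$, and
$\partial_sw=pw$.
\item $\inner{m}{m}=-a$, $\lambda=2b-a$, and $\inner{x''}{x''}=a-4b$.
\item $\partial_s^2(w^2)=(2b+\Xi)\,w^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Because $\inner{wy}{x}=-1$, we can write $wy=m+Y+\alpha x$. Taking means gives
$\M[Y]=0$ and $\M[\alpha]=0$. Since $wy$ is null,
$2\alpha=\inner{m}{m}+|Y|^2$. It follows that
\[
 \inner{m}{m}=-a,\qquad 2\alpha=|Y|^2-a .
\]
Differentiating in $t$, we find
$|\partial_tY|^2=\inner{\partial_t(wy)}{\partial_t(wy)}=w^2$. So $|\dot Y|=1$,
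and Wirtinger's inequality gives $a\le1$. This proves (i).

The definition of $w$ gives $\partial_sw=pw$. By \eqref{eq:normal},
$\inner{m}{x'}=\M[p]=0$, and (ii) follows.

By Lemma~\ref{lem:EL},
\[
 \partial_sp=p^2+\inner{wy}{\lambda x+m}=p^2-\lambda-a-\alpha .
\]
Differentiating $\int pw\dd t=0$ gives $\M[p^2+\partial_sp]=0$, that is,
$\lambda=2b-a$. Then $\inner{x''}{x''}=-2\lambda-a=a-4b$. Finally,
\[
 \partial_s^2(w^2)=(4p^2+2\partial_sp)w^2=(6p^2-4b-2\alpha)w^2=(2b+\Xi)w^2 .
 \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:cover}
If $b\equiv0$ or $\tilde b\equiv0$, then $\Gamma$ is equal to some
$\Hopf_{k,l}$, up to a M\"obius transformation and reparametrization.
\end{lemma}

\begin{proof}
Suppose that $b\equiv0$. Then $\partial_sw=0$, so $w$ is constant by
\eqref{eq:normal}. Hence $\tilde b\equiv0$, and $m$ is a constant timelike
vector. After a Lorentz transformation, $m=(\sqrt a,0)$. From
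$\inner{x}{m}=-1$ we get $x=a^{-1/2}(1,\gamma_1)$, and the equation
$x''=-ax+m$ becomes $\gamma_1''=-a\gamma_1$. So $\gamma_1$ covers a great circle
with constant speed. The vector $\tilde m=\frac{w^2}{2\pi}\int x\dd s$ is then
also a multiple of $(1,0)$, and the same argument applies to $\gamma_2$. As $w$
is constant, so is $\gamma_1(s)\cdot\gamma_2(t)$. This function has mean zero,
so the two circles lie in orthogonal planes.
\end{proof}

\begin{lemma}\label{lem:span}
The vectors $x(s)$ and $y(t)$ span a space of dimension at least five.
\end{lemma}

\begin{proof}
Otherwise $\Gamma$ lies in a round two-sphere $\Sigma$. Since $\gamma_2$ is
connected, the component $\Sigma'$ of $\Sigma\setminus\gamma_2$ containing
$\gamma_1$ is simply connected. The metric $\rho_2^2g_0$ is complete on
$\Sigma'$, because $\rho_2\ge c/\operatorname{dist}(\cdot,\gamma_2)$ for some
$c>0$. In a stereographic chart of $\Sigma$ with pole off $\gamma_2$, this
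metric is $\varrho^2|\mathrm dz|^2$, where $\varrho(z)$ is the integral of
$|z-z'|^{-2}$ over the points $z'$ of the image of $\gamma_2$. Each function
$\log|z-z'|^{-2}$ is harmonic off $\gamma_2$, so $\log\varrho$ is subharmonic,
and the curvature is nonpositive. By the Cartan--Hadamard theorem, $\Sigma'$
contains no closed geodesic. But $\gamma_1$ is one.
\end{proof}

\section{Multiplicity and nonpositive directions}\label{sec:index}

In this section, we apply one family of test fields twice: first to prove
Theorem~\ref{thm:mult}, and then to find negative directions.

For a nonzero future causal vector $v$, put
\[
 P=-\inner{x}{v}\ge0,\qquad J_v=Px'-P'x .
\]
Then $J_v$ takes values in $v^\perp$, where the Lorentz product is positive
semidefinite. We have $J_v'=Px''-P''x$ and $\inner{x''}{x}=-1$, so
Proposition~\ref{prop:moments} gives
\begin{equation}\label{eq:J}
 \inner{J_v}{J_v}=P^2,\qquad \inner{J_v'}{J_v'}=(a-4b)P^2+2PP'' .
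\end{equation}

The function $\inner{x''}{x''}$ is twice the real Schwarzian derivative of
Ahlfors \cite{Ahlfors}. Given the bound $\inner{x''}{x''}\le1$, the next proof
is the Sturm comparison behind the injectivity criterion of Chuaqui and Gevirtz
\cite{CG}.

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
We may assume that the component is $\gamma_1$. Let $v$ be a lift of the given
point. Then $P$ vanishes exactly when $\gamma_1$ passes through that point, and
at each zero $P'=0$ and $P''>0$. Let $0$ and $\ell$ be consecutive zeros. The
function $\psi=\sqrt P$ is smooth on $[0,\ell]$. Since
$\inner{J_v}{J_v'}=PP'$, the Cauchy--Schwarz inequality in $v^\perp$ gives
$\inner{J_v'}{J_v'}\ge P'^2$ on $(0,\ell)$. By \eqref{eq:J} and $a-4b\le1$,
\[
 0\le P^2+2PP''-P'^2=\psi^3(4\psi''+\psi).
\]
Therefore
\[
 0\le\int_0^\ell(4\psi''+\psi)\sin\frac{\pi s}{\ell}\dd s
 =\Bigl(1-\frac{4\pi^2}{\ell^2}\Bigr)\int_0^\ell\psi\sin\frac{\pi s}{\ell}\dd s,
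\]
and $\ell\ge2\pi$. Summing over the intervals between zeros gives
$E(\Gamma)=\pi L\ge2\pi^2k$.
\end{proof}

On smooth $L$-periodic functions, define
\[
 \cA f=-f''+(2b-a)f,\qquad
 (\cT g)(s)=\M[wg]=\frac1{2\pi}\int w(s,t)^2g(t)\dd t .
\]
The operator $\widetilde{\cT}$ is the adjoint of $\cT$. The Euler--Lagrange
equations read
\begin{equation}\label{eq:system}
 \cA x+\cT y=0,\qquad \widetilde{\cA}y+\widetilde{\cT}x=0,
\end{equation}
and the quadratic form of this system is
\[
 \cQ(f,g)=(f,\cA f)+(g,\widetilde{\cA}g)+2(f,\cT g).
\]

\begin{proposition}\label{prop:two}
If $b\not\equiv0$, then $\cA$ has at least two negative eigenvalues.
\end{proposition}

\begin{proof}
Suppose not, and let $\varphi$ be the first eigenfunction of $\cA$. Then
$(f,\cA f)\ge0$ for all $f\perp\varphi$. The linear map
\[
 \Omega v=\int\varphi\,\bigl(\inner{x'}{v}x-\inner{x}{v}x'\bigr)\dd s
\]
is skew for the Lorentz product. It generates a flow on the closed ball of
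future causal rays, and this flow has a fixed point by Brouwer's theorem. So
there is a nonzero future causal vector $v$ with
$\int\varphi J_v\dd s=\Omega v\in\R v$.

Choose vectors $e_i\in v^\perp$ such that $\inner{z}{z}=\sum_i\inner{z}{e_i}^2$
for all $z\in v^\perp$. The functions $f_i=\inner{J_v}{e_i}$ are orthogonal to
$\varphi$. By \eqref{eq:J},
\[
 0\le\sum_i(f_i,\cA f_i)
 =\int\bigl((a-4b)P^2+2PP''+(2b-a)P^2\bigr)\dd s
 =-2\int(bP^2+P'^2)\dd s .
\]
Thus $P$ is constant. It is not zero, because $\gamma_1$ is not constant. Hence
$b\equiv0$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:seven}
If $b\not\equiv0$, then $\cQ\le0$ on a seven-dimensional space of smooth pairs.
\end{proposition}

\begin{proof}
By \eqref{eq:system}, every pair $(\inner{x}{v},\inner{y}{v})$ lies in the
kernel of the bilinear form of $\cQ$. By Lemma~\ref{lem:span}, these pairs form
a space of dimension at least five. By Proposition~\ref{prop:two}, $\cQ$ is
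negative definite on a two-dimensional space of pairs $(f,0)$. The sum of the
two spaces is direct, and $\cQ\le0$ on it.
\end{proof}

\section{An inequality for closed curves}\label{sec:curves}

In this section, we estimate $\Xi$ in terms of $b$ and the Wirtinger deficit
$1-a$. The statement concerns a single Euclidean curve, and all decimals in it
are exact.

For a real function $F$ on $\R/2\pi\Z$, let
$\widehat F_\nu=\frac1{2\pi}\int_0^{2\pi}Fe^{-i\nu\phi}\dd\phi$ and
$\M[F]=\widehat F_0$. We use the seminorm
\[
 |F|_{-1}^2=\sum_{\nu\ge1}\frac{2|\widehat F_\nu|^2}{\nu^2}.
\]
By Parseval's identity,
\begin{equation}\label{eq:dual}
 |\M[Fh]|\le|F|_{-1}\,\M[\dot h^2]^{1/2}\qquad\text{if }\M[F]=0 .
\end{equation}

\begin{proposition}\label{prop:curve}
Let $Y:\R/2\pi\Z\to\R^n$ be smooth, with $|\dot Y|=1$ and $\M[Y]=0$. Let $e$ be
a unit vector, and put
\[
 p=Y\cdot e,\quad a=\M[|Y|^2],\quad b=\M[p^2],\quad
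 u=1-a+\frac b5,\quad \xi=\bigl|6p^2-|Y|^2\bigr|_{-1}.
\]
Then $u\ge0$ and
\begin{equation}\label{eq:curve}
 \xi^2+0.7\,u^2\le6.16\,b+2.25\,u .
\end{equation}
\end{proposition}

\begin{proof}
Write $Y=pe+Z$ with $Z\perp e$. Let $\Pi$ be the Fourier multiplier equal to
$\frac13$ on the frequencies $\pm1$, to $1$ on the frequencies $\pm2$, and to
$0$ on all others. Since $\dot p^2+|\dot Z|^2$ is constant,
\[
 6p^2-|Y|^2=F_p-F_Z,\qquad
 F_p=5p^2-\Pi(\dot p^2),\qquad F_Z=|Z|^2+\Pi(|\dot Z|^2).
\]
Put
\[
 N_p=\M[\dot p^2],\quad N_Z=\M[|\dot Z|^2],\quad
 u_p=N_p-\tfrac45b,\quad u_Z=N_Z-\M[|Z|^2].
\]
Then $N_p+N_Z=1$ and $u_p+u_Z=u$, and $u_p,u_Z\ge0$ by Wirtinger's inequality.
We shall prove that
\begin{align}
 |F_p|_{-1}^2+0.7\,u_p^2&\le N_p\,(6.16\,b+2.25\,u_p),\label{eq:Fp}\\
 |F_Z|_{-1}^2+0.7\,u_Z^2&\le N_Z\cdot2.25\,u_Z .\label{eq:FZ}
\end{align}
These imply \eqref{eq:curve}, since the triangle and Cauchy--Schwarz
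inequalities give
\[
 \sqrt{\xi^2+0.7u^2}
 \le\sqrt{N_p(6.16b+2.25u_p)}+\sqrt{N_Z\cdot2.25u_Z}
 \le\sqrt{6.16b+2.25u}.
\]

\smallskip
\emph{Step 1: estimates common to both parts.}
Let $\eta$ be $p$ or $Z$, and put
\[
 \alpha_k=\sqrt2\,|\widehat\eta_k|,\qquad
 U=\alpha_1^2,\qquad V=\alpha_2^2,\qquad W=\sum_{k\ge3}k^2\alpha_k^2 .
\]
Then $\M[|\eta|^2]=\sum_{k\ge1}\alpha_k^2$ and $N_\eta=U+4V+W$. The $\nu$-th
Fourier coefficients of $|\eta|^2$ and $|\dot\eta|^2$ are
\begin{equation}\label{eq:conv}
 \sum_{j+k=\nu}\widehat\eta_j\cdot\widehat\eta_k
 \qquad\text{and}\qquad
 -\sum_{j+k=\nu}jk\,\widehat\eta_j\cdot\widehat\eta_k,
\end{equation}
where $j,k$ run over the nonzero integers.

Suppose that $|\mu_k|\le\mu\,k(k+1)$ for $k\ge3$. For $k\ge2$, write
$\mu_k\alpha_k\alpha_{k+1}$ as the product of $3\mu_k\alpha_k/(k+1)$ and
$(k+1)\alpha_{k+1}/3$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:mode1}
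 \Bigl(\sum_{k\ge1}|\mu_k|\alpha_k\alpha_{k+1}\Bigr)^2
 \le\Bigl(V+\frac W9\Bigr)\bigl(\mu_1^2U+\mu_2^2V+9\mu^2W\bigr).
\end{equation}

For $\nu\ge3$, let $c_\nu$ be the modulus of the first sum in \eqref{eq:conv}.
Then
\[
 c_\nu\le\sum_{j\ge1}\alpha_j\alpha_{\nu+j}
        +\sum_{1\le j\le\nu/2}\alpha_j\alpha_{\nu-j}.
\]
The indices $\nu\pm j$ occurring here are distinct and at least $2$. Hence
\[
 c_\nu^2\le(4V+W)\Bigl(\sum_{j\ge1}\frac{\alpha_j^2}{(\nu+j)^2}
        +\sum_{1\le j\le\nu/2}\frac{\alpha_j^2}{(\nu-j)^2}\Bigr).
\]
Multiply by $2/\nu^2$ and sum over $\nu\ge3$. Put
$\sigma=\sum_{k\ge3}k^{-2}(k+1)^{-2}=\frac{\pi^2}{3}-\frac{59}{18}<0.0121$. The
coefficient of $(4V+W)\alpha_j^2$ is at most
\[
 \sum_{\nu\ge3}\frac2{\nu^2(\nu+j)^2}+\sum_{k\ge2}\frac2{k^2(k+j)^2}
 \le4\sigma+\frac1{2(j+2)^2}.
\]
This is less than $0.104$ for $j=1$ and less than $0.08$ for $j\ge2$. Therefore
\begin{equation}\label{eq:tail}
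 \sum_{\nu\ge3}\frac{2c_\nu^2}{\nu^2}\le
 R:=(4V+W)\Bigl(0.104\,U+0.08\,V+\frac{0.08}{9}\,W\Bigr).
\end{equation}

\smallskip
\emph{Step 2: proof of \eqref{eq:Fp}.}
Take $\eta=p$. By \eqref{eq:conv}, the first Fourier coefficient of $F_p$ is
bounded by the sum in \eqref{eq:mode1} with $\mu_k=5-\frac13k(k+1)$. Here
$\mu_1=\frac{13}3$, $\mu_2=3$, and we can take $\mu=\frac13$. The second
coefficient is bounded by
\[
 3U+2\alpha_1\alpha_3+3\alpha_2\alpha_4+\sum_{k\ge3}k(k+2)\alpha_k\alpha_{k+2}
 \le\frac{29}9U+\frac9{32}V+W,
\]
because $2\alpha_1\alpha_3\le\frac29U+\frac92\alpha_3^2$,
$3\alpha_2\alpha_4\le\frac9{32}V+8\alpha_4^2$, and the last sum is at most
$W-\frac92\alpha_3^2-8\alpha_4^2$. The higher frequencies contribute at most
$25R$ to $|F_p|_{-1}^2$. Moreover
$u_p=\sum(k^2-0.8)\alpha_k^2\le0.2U+3.2V+W$. So the left side of \eqref{eq:Fp}
is at most
\begin{multline*}
 \Bigl(V+\frac W9\Bigr)\Bigl(\frac{338}9U+18V+2W\Bigr)
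 +\frac12\Bigl(\frac{29}9U+\frac9{32}V+W\Bigr)^2\\
 +25R+0.7\,(0.2U+3.2V+W)^2 .
\end{multline*}
Since $6.16b+2.25u_p=\sum(2.25k^2+4.36)\alpha_k^2$, the right side is at least
\[
 (U+4V+W)(6.61U+13.36V+2.25W).
\]
The table lists the coefficients of the four terms on the left, rounded upward,
and those of this lower bound.
\[
\begin{array}{l|rrrrrr}
 &U^2&UV&V^2&UW&VW&W^2\\\hline
 \text{frequency }1   &0   &37.56&18   &4.18&4    &0.23\\
 \text{frequency }2   &5.20&0.91 &0.04 &3.23&0.29 &0.50\\
 25R                  &0   &10.40&8    &2.60&2.89 &0.23\\
 0.7u_p^2             &0.03&0.90 &7.17 &0.28&4.48 &0.70\\\hline
 \text{right side}    &6.61&39.80&53.44&8.86&22.36&2.25
\end{array}
\]
As $U,V,W\ge0$, the right side minus the left side is at least
\[
 1.38\,U^2-(9.97V+1.43W)\,U+\bigl(20.23V^2+10.7\,VW+0.59W^2\bigr).
\]
This quadratic in $U$ is nonnegative, since
\[
 (9.97V+1.43W)^2\le100V^2+29VW+2.1W^2
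 \le5.52\,\bigl(20.23V^2+10.7\,VW+0.59W^2\bigr).
\]

\smallskip
\emph{Step 3: proof of \eqref{eq:FZ}.}
Take $\eta=Z$. For the first Fourier coefficient of $F_Z$ we use
\eqref{eq:mode1} with $\mu_k=1+\frac13k(k+1)$, so that $\mu_1=\frac53$,
$\mu_2=3$, and $\mu=\frac5{12}$. In the second coefficient the terms
$\widehat\eta_1\cdot\widehat\eta_1$ cancel, and the rest is bounded by
\[
 \sum_{k\ge1}(k+1)^2\alpha_k\alpha_{k+2}
 \le\frac43\sum_{k\ge1}k(k+2)\alpha_k\alpha_{k+2}\le\frac43\sqrt{N_ZW}.
\]
Also $3V+\frac89W\le u_Z\le3V+W$. So the left side of \eqref{eq:FZ} is at most
\begin{align*}
 &\Bigl(V+\frac W9\Bigr)\Bigl(\frac{50}9U+18V+\frac{25}8W\Bigr)
   +\frac89W(U+4V+W)+R+0.7\,(3V+W)^2\\
 &\qquad\le5.98\,UV+24.62\,V^2+1.62\,UW+13.01\,VW+1.95\,W^2 .
\end{align*}
The right side is at least
\[
 (U+4V+W)(6.75V+2W)=6.75\,UV+27V^2+2UW+14.75\,VW+2W^2 .
\]
Comparing coefficients completes the proof.
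\end{proof}

\section{Positivity in codimension six}\label{sec:coercive}

In this section, we bound the nonlocal term of $\cQ$ by the two local terms. By
Proposition~\ref{prop:moments}, we may apply Proposition~\ref{prop:curve} to
$Y(s,\cdot)$ with $e=x'(s)$. This gives functions $u(s)\ge0$ and
$\xi(s)=|\Xi(s,\cdot)|_{-1}$ satisfying \eqref{eq:curve}. Put
\[
 \cB f=-f''+2bf,\qquad
 \|f\|_*^2=\int(f'^2+bf^2)\dd s,\qquad
 \|g\|_*^2=\int(g'^2+\tilde bg^2)\dd t,
\]
where $f$ always denotes a function of $s$ and $g$ a function of $t$. The
operator $\cB$ is nonnegative. It is invertible on smooth periodic functions if
$b\not\equiv0$.

\begin{lemma}\label{lem:coupling}
If $f=\cB\Phi$, then $|(f,\cT g)|\le\|\xi\Phi\|\,\|g\|_*$.
\end{lemma}

\begin{proof}
Put $h=wg$. Proposition~\ref{prop:moments}(iv) gives $\cB\cT g=-\M[\Xi h]$. By
\eqref{eq:dual},
\[
 |(f,\cT g)|=|(\Phi,\cB\cT g)|
 \le\|\xi\Phi\|\Bigl(\int\M[\dot h^2]\dd s\Bigr)^{1/2}.
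\]
Now $\dot h=g'+\tilde pg$, since $\partial_tw=\tilde pw$. The means of $1$,
$\tilde p$, and $\tilde p^2$ with respect to $w\dd s/2\pi$ are $1$, $0$, and
$\tilde b$. Hence
\[
 \int\M[\dot h^2]\dd s=\frac1{2\pi}\iint(g'+\tilde pg)^2w\dd s\dd t=\|g\|_*^2 .
 \qedhere
\]
\end{proof}

Let $\mathcal H$ be the space of smooth $L$-periodic functions orthogonal to
$1$, $\cos(2\pi s/L)$, and $\sin(2\pi s/L)$.

\begin{lemma}\label{lem:diagonal}
Suppose that $L\le\frac{10}3\pi$. If $\Phi\in\mathcal H$ and $f=\cB\Phi$, then
\[
 (f,\cA f)\ge\|\xi\Phi\|\,\|f\|_*+0.03\,\|\Phi\|^2 .
\]
\end{lemma}

\begin{proof}
We have $\|\Phi'\|^2\ge(4\pi/L)^2\|\Phi\|^2\ge1.44\,\|\Phi\|^2$, and so
\begin{equation}\label{eq:high}
 (f,\Phi)\ge\int(1.44+2b)\Phi^2\dd s .
\end{equation}
Since $\cB$ is nonnegative on $f-\frac74\Phi$,
\[
 (f,\cB f)\ge\frac72\|f\|^2-\frac{49}{16}(f,\Phi).
\]
Recalling that $u=1-a+b/5$, we obtain
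\begin{align*}
 (f,\cA f)-\frac15\|f\|_*^2
 &=\frac45(f,\cB f)+\int(u-1)f^2\dd s\\
 &\ge\int(1.8+u)f^2\dd s-2.45\,(f,\Phi).
\end{align*}
Next we use the pointwise inequality
$(1.8+u)f^2\ge6.3f\Phi-3.15^2\,\Phi^2/(1.8+u)$ and then \eqref{eq:high}. This
gives
\begin{equation}\label{eq:lower}
 (f,\cA f)-\frac15\|f\|_*^2
 \ge\int\Bigl(5.544+7.7\,b-\frac{3.15^2}{1.8+u}\Bigr)\Phi^2\dd s .
\end{equation}
On the other hand, $(2.25-0.7u)(1.8+u)=4.05+0.99u-0.7u^2\le4.41$ for every $u$.
So \eqref{eq:curve} implies
\[
 \frac54\,\xi^2\le7.7\,b+\frac{5.5125\,u}{1.8+u}
 =7.7\,b+5.5125-\frac{3.15^2}{1.8+u}.
\]
Inserting this in \eqref{eq:lower} yields
\[
 (f,\cA f)\ge\frac15\|f\|_*^2+\frac54\|\xi\Phi\|^2+0.03\,\|\Phi\|^2 .
\]
The sum of the first two terms on the right is at least
$\|\xi\Phi\|\,\|f\|_*$.
\end{proof}

\begin{proposition}\label{prop:six}
Suppose that $L\le\frac{10}3\pi$. For all $\Phi,\Psi\in\mathcal H$,
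\[
 \cQ(\cB\Phi,\widetilde{\cB}\Psi)\ge0.03\,\bigl(\|\Phi\|^2+\|\Psi\|^2\bigr).
\]
\end{proposition}

\begin{proof}
Put $f=\cB\Phi$ and $g=\widetilde{\cB}\Psi$. We apply Lemma~\ref{lem:coupling}
in both orders of the components and take the geometric mean:
\[
 2|(f,\cT g)|
 \le2\bigl(\|\xi\Phi\|\,\|g\|_*\,\|\tilde\xi\Psi\|\,\|f\|_*\bigr)^{1/2}
 \le\|\xi\Phi\|\,\|f\|_*+\|\tilde\xi\Psi\|\,\|g\|_* .
\]
Now apply Lemma~\ref{lem:diagonal} to each component.
\end{proof}

\section{Proof of the explicit gap}\label{sec:gap}

In this section, we compare the two dimension counts and then apply the result
to minimizers.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $L=E(\Gamma)/\pi\le\frac{10}3\pi$. Suppose that $b\not\equiv0$ and
$\tilde b\not\equiv0$. Then $\cB$ and $\widetilde{\cB}$ are invertible, so
$\cB\mathcal H\times\widetilde{\cB}\mathcal H$ has codimension six in the space
of smooth pairs. It therefore contains a nonzero element of the
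seven-dimensional space of Proposition~\ref{prop:seven}. For this element
$\cQ\le0$, which contradicts Proposition~\ref{prop:six}.

Hence $b\equiv0$ or $\tilde b\equiv0$. By Lemma~\ref{lem:cover}, $\Gamma$ is a
reparametrized M\"obius image of some $\Hopf_{k,l}$. The bound
$2\pi^2kl\le\frac{10}3\pi^2$ forces $k=l=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lk}]
Fix $k\ge1$. We first show that $E$ has a minimizer among rectifiable pairs with
$|\lk|=k$, using the normalization of \cite[Proposition 3.1]{LL}. After a
M\"obius transformation, a pair in this class has the following form in a fixed
stereographic chart: $\gamma_1$ passes through infinity, while $\gamma_2$ passes
through $0$ and has diameter $1$. Since $\lk\ne0$, the curve $\gamma_1$ meets
the closed unit ball. The spherical lengths $L_1$ and $L_2$ are therefore at
least $1$. If $d$ is the distance between the components, then
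\[
 E\ge\frac{L_1L_2}4,\qquad
 E\ge\int_0^1\!\!\int_0^1\frac{\dd s\dd t}{(d+s+t)^2}.
\]
Thus, along a normalized minimizing sequence, the lengths are bounded above and
$d$ is bounded away from zero. With constant-speed parametrizations, a
subsequence converges uniformly to a disjoint Lipschitz pair with $|\lk|=k$. The
speeds of the limit curves do not exceed the limits of the speeds, so this pair
is a minimizer.

Replacing a short arc of one component by a nearby arc does not change the
linking number. So each component of any minimizer locally minimizes length in
the metric $\rho_j^2g_0$ of the other component, and is a smooth closed
geodesic. With constant-speed parametrizations, the minimizer is thus a weakly
critical pair in $\sA_3$. By Theorem~\ref{thm:main}, either it lies in
${\rm G}\cdot\Hopf$ or its energy exceeds $\frac{10}3\pi^2$. For $k=1$ the first
case holds, since $\Hopf$ is a competitor. For $k\ge2$ the second case holds,
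since $|\lk(\Hopf)|=1$.
\end{proof}

\begin{remark}
Proposition~\ref{prop:seven} requires no energy bound. The statement expected in
Remark~\ref{rem:optimal} would therefore follow if $\cQ$ were positive on some
subspace of codimension six whenever $L<4\pi$. This is true of the local part of
$\cQ$, because $2b-a\ge-1$ and $-\partial_s^2-1$ is positive on $\mathcal H$ for
$L<4\pi$. What is missing is an estimate of the nonlocal term $(f,\cT g)$ for
$\frac{10}3\pi<L<4\pi$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AMN}
I.~Agol, F.~C. Marques, and A.~Neves,
\emph{Min-max theory and the energy of links},
J. Amer. Math. Soc. \textbf{29} (2016), 561--578.

\bibitem{Ahlfors}
L.~V. Ahlfors,
\emph{Cross-ratios and Schwarzian derivatives in $\R^n$},
Complex Analysis, Birkh\"auser, Basel, 1988, 1--15.

\bibitem{CG}
M.~Chuaqui and J.~Gevirtz,
\emph{Simple curves in $\R^n$ and Ahlfors' Schwarzian derivative},
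Proc. Amer. Math. Soc. \textbf{132} (2004), 223--230.

\bibitem{FHW}
M.~H. Freedman, Z.-X. He, and Z.~Wang,
\emph{M\"obius energy of knots and unknots},
Ann. of Math. (2) \textbf{139} (1994), 1--50.

\bibitem{HL}
E.~M. Harrell II and M.~Loss,
\emph{On the Laplace operator penalized by mean curvature},
Comm. Math. Phys. \textbf{195} (1998), 643--650.

\bibitem{He}
Z.-X. He,
\emph{On the minimizers of the M\"obius cross energy of links},
Experiment. Math. \textbf{11} (2002), 244--248.

\bibitem{Hersch}
J.~Hersch,
\emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques
homog\`enes},
C. R. Acad. Sci. Paris S\'er. A-B \textbf{270} (1970), A1645--A1648.

\bibitem{KK}
D.~Kim and R.~Kusner,
\emph{Torus knots extremizing the M\"obius energy},
Experiment. Math. \textbf{2} (1993), 1--9.

\bibitem{LO}
R.~Langevin and J.~O'Hara,
\emph{Conformally invariant energies of knots},
J. Inst. Math. Jussieu \textbf{4} (2005), 219--280.

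\bibitem{LL}
C.~Li and R.~Li,
\emph{A gap theorem for the M\"obius cross energy near the Hopf link},
arXiv:2609.12102 (2026).

\bibitem{LY}
P.~Li and S.-T. Yau,
\emph{A new conformal invariant and its applications to the Willmore conjecture
and the first eigenvalue of compact surfaces},
Invent. Math. \textbf{69} (1982), 269--291.

\bibitem{MN}
A.~Mondino and H.~T. Nguyen,
\emph{A gap theorem for Willmore tori and an application to the Willmore flow},
Nonlinear Anal. \textbf{102} (2014), 220--225.

\bibitem{Ohara}
J.~O'Hara,
\emph{Energy of a knot},
Topology \textbf{30} (1991), 241--247.

\end{thebibliography}

\end{document}
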